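\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,hyperref}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Proposition}[Th]{Proposition}
\newtheorem{Corollary}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Th]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\X}{\mathfrak X}
\newcommand{\p}{\mathfrak p}
\newcommand{\Lp}{\mathscr L}
\newcommand{\Lalg}{L^{\mathrm{alg}}}
\newcommand{\ba}{\mathbf a}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\GL}{GL}
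\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\N}{N}

\begin{document}

\title[Twisted Rankin--Selberg convolutions]{Non-vanishing modulo $p$ and Iwasawa invariants for twisted Rankin--Selberg convolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F67, 11R23 (primary), 11F27, 11F37}
\keywords{Iwasawa invariants, non-vanishing modulo $p$, triple product L-functions, theta series}

\begin{abstract}
Let $f$ and $g$ be newforms of weights $k>l$, and let $\theta(\xi)$ be a theta series of weight at most $k-l$ attached to an imaginary quadratic field. Assume that their triple product is self-dual, with all local signs $+1$. We study the central values of the degree eight L-functions of $f\times g\times\theta(\xi\chi)$, as $\chi$ runs over ring class characters of $\ell$-power conductor. For $p$ outside an explicit finite set, we show that if one normalized value is non-zero modulo a prime above $p$, then a positive proportion of them are. Nothing is assumed about ordinarity or about the residual representations. It follows that the vanishing of the $\mu$-invariant of the anticyclotomic $p$-adic L-function passes from one twist to a positive proportion of all twists.
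\end{abstract}

\maketitle

\section{Introduction}

Let $f$ and $g$ be cuspidal newforms of weights $k>l\geq 1$ and levels $N_f$ and $N_g$. Let $K=\Q(\sqrt{-D})$ be an imaginary quadratic field of discriminant $-D$, class number $h_K$ and character $\eta_K$. Let $p$ be a prime. We identify $\C$ with $\overline\Q_p$. This gives a valuation $\ord$ and an absolute value $|\cdot|_p$ on $\C$, and a prime $\p$ of $\overline\Q$.

Congruences between modular forms carry information about Iwasawa invariants from one form to another, provided that a $\mu$-invariant is known to vanish. Ray, Sujatha and Vatsal \cite{RSV} proved a theorem of this kind for the symmetric square. Their hypothesis $\mu=0$ is a statement about the non-vanishing of L-values modulo $\p$. Congruences cannot supply it, because they never leave a given residual representation.

The classical theorems on non-vanishing modulo $\p$ concern $\GL_1$ and $\GL_2$. For cyclotomic twists there are the theorems of Ferrero--Washington \cite{FW} and Ash--Stevens \cite{AS}, and the recent preprint \cite{Gr26}. For anticyclotomic twists there is the work of Vatsal \cite{Va} and Hida \cite{Hi}, extended in \cite{CH,Hs14,Hil26}. In these cases the L-value is a period over a torus, and the twisting characters are the characters of the same torus. Fourier inversion then reduces matters to a bounded number of modular symbols, or of values at CM points. For the symmetric square, or the convolution of two cusp forms, the L-value is a Petersson product on a modular curve whose level grows with the character, and this reduction is not available.

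The goal of this paper is to prove a theorem of Vatsal's type for the convolution $f\times g$. Let $\xi$ be a unitary Hecke character of $K$ with $\xi_\infty(z)=(z/|z|)^{m-1}$, where $m\geq1$, and let $\theta(\xi)$ be its theta series, of weight $m$. Write $\pi_1,\pi_2,\pi(\xi)$ for the unitary automorphic representations attached to $f,g,\theta(\xi)$. Our running assumptions are as follows.
\begin{itemize}
\item We have $k\geq l+m$, and $\pi(\xi)$ is cuspidal.
\item The product of the three central characters is trivial.
\item The local root number of $\pi_1\times\pi_2\times\pi(\xi)$ is $+1$ at every finite prime.
\end{itemize}
The last condition holds at any prime where one factor is a principal series \cite{Pr}. It is therefore automatic if $(N_f,N_g)=1$. Put
\[
L(\xi)=L(\tfrac12,\pi_1\times\pi_2\times\pi(\xi)),\qquad
\Lalg(\xi)=\frac{L(\xi)}{\pi^{2k}\langle f,f\rangle^2},
\]
where the L-function has no archimedean factor. The number $\Lalg(\xi)$ is algebraic \cite{HK91,HK04}.

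Fix a prime $\ell\nmid 2N_fN_gD$, which may be split or inert in $K$. Let $\X$ be the group of ring class characters of $\ell$-power conductor that are trivial on the ramified primes of $K$. It has finite index in the group of all ring class characters of $\ell$-power conductor. A subset of $\X$ has \emph{positive proportion} if its lower density, with respect to the conductor, is positive. Let $\gamma_i$ be the ratio of the two Satake parameters of $\pi_i$ at $\ell$. We say that $\p$ is \emph{admissible} if $p\nmid \ell h_K$ and
\begin{equation}\label{adm}
\ell\not\equiv\pm xy \pmod\p\qquad\text{for all } x,y\in\{1,\gamma_1^{\pm1},\gamma_2^{\pm1}\}.
\end{equation}
The $\gamma_i$ have complex absolute value $1$, so this excludes only finitely many $p$. Our main result is the following.

\begin{Th}\label{main}
Suppose that $\p$ is admissible. Then
\[
\ord \Lalg(\xi\chi)\leq \ord \Lalg(\xi)
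\]
for a positive proportion of $\chi\in\X$. In particular, if $\Lalg(\xi)\not\equiv0\pmod\p$, then $\Lalg(\xi\chi)\not\equiv0\pmod\p$ for a positive proportion of $\chi$.
\end{Th}

\begin{Th}\label{units}
Suppose that $L(\xi)\neq0$. Then for all but finitely many $p$, and every $\p\mid p$, the following statements hold.
\begin{enumerate}
\item $\Lalg(\xi\chi)$ is $\p$-integral for every $\chi\in\X$ such that $\pi(\xi\chi)$ is cuspidal.
\item $\Lalg(\xi\chi)$ is a $\p$-adic unit for a positive proportion of $\chi\in\X$.
\end{enumerate}
\end{Th}

\begin{Remark}
In Theorem \ref{main}, the prime $p$ may divide the levels, the forms need not be ordinary, and the residual representations are arbitrary. The character $\xi$ may be ramified at $\ell$, so any cuspidal member of the family can serve as the starting point. The case $(k,l,m)=(2,1,1)$ covers the values $L(E,\rho\otimes\operatorname{Ind}\xi\chi,1)$, where $E$ is an elliptic curve and $\rho$ is an odd irreducible Artin representation of dimension two.
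\end{Remark}

We turn to Iwasawa invariants. Let $\Gamma$ be the Galois group of the anticyclotomic $\Z_p$-extension of $K$, and let $\cO$ be the ring of integers of a finite extension of $\Q_p$. We call elements $\Lp_\chi\in\cO[\chi][[\Gamma]]$, for $\chi\in\X$, a \emph{family of $p$-adic L-functions} if
\begin{equation}\label{interp}
2\ord\nu(\Lp_\chi)=\ord\Lalg(\xi\chi\nu)+e(\nu)
\end{equation}
for every character $\nu$ of $\Gamma$ of sufficiently large finite order, with $e(\nu)\in\Q$ independent of $\chi$. Hsieh's triple product $p$-adic L-functions \cite{Hs21}, which are normalized with Hida's canonical period, give such a family in the ordinary case. We recall them in Section \ref{s3}.

\begin{Th}\label{iwasawa}
Suppose that $\p$ is admissible and $p\nmid N_f$. Let $(\Lp_\chi)$ be a family of $p$-adic L-functions with $\Lp_1\neq0$. Then a positive proportion of $\chi\in\X$ satisfy both of the following.
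\begin{enumerate}
\item $\mu(\Lp_\chi)\leq\mu(\Lp_1)$.
\item If $\mu(\Lp_\chi)=\mu(\Lp_1)$, then $\lambda(\Lp_\chi)\leq\lambda(\Lp_1)$.
\end{enumerate}
\end{Th}

The characters in $\X$ are pairwise incongruent modulo $\p$. Thus the property $\mu=0$ spreads from one residual representation to infinitely many. For large $p$, no hypothesis on $\Lp_1$ is needed.

\begin{Corollary}\label{cor}
Suppose that $l,m\geq2$, that the greatest common divisor of the three levels is squarefree, and that $L(\xi)\neq0$. Let $p$ be sufficiently large and split in $K$, and let $f$ and $g$ be ordinary at $\p$. Then Hsieh's $p$-adic L-functions satisfy $\mu(\Lp_\chi)=\lambda(\Lp_\chi)=0$ for a positive proportion of $\chi\in\X$.
\end{Corollary}

\begin{Remark}
We do not prove that the cyclotomic $\mu$-invariant in \cite{RSV} vanishes. Our twists are anticyclotomic, and the weights of $f$ and $g$ must differ. We also obtain only a positive proportion of characters, where Vatsal obtains all but finitely many, and we make no claim about Selmer groups.
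\end{Remark}

We now sketch the argument, taking $k=l+1$ and $\xi$ unramified at $\ell$. If $\chi$ has conductor $\ell^n$, then $L(\xi\chi)$ is essentially the square of the Petersson product of $f$ with $g(\ell^{2n}z)\theta(\xi\chi)$. Summing over all $\chi$ of conductor dividing $\ell^n$ replaces $\theta(\xi\chi)$ with the theta series of the order $\Z+\ell^n\cO_K$. Up to congruence conditions, this is a product $\vartheta(z)\vartheta(D\ell^{2n}z)$ of two Jacobi theta functions. The sum is therefore the integral of
\[
\overline{f(z)}\,\vartheta(z)\cdot g(\ell^{2n}z)\,\vartheta(D\ell^{2n}z).
\]
This is a matrix coefficient of the Hecke operator $T(\ell^{2n})$ between two \emph{fixed} forms of half-integral weight. As a function of $n$, it satisfies a linear recurrence whose roots come in reciprocal pairs.

On the other hand, the contribution of any one character eventually satisfies a recurrence whose roots are of the form $\pm\gamma_i^{\pm1}\ell^{-1/2}$. If $\p$ is admissible, no two of these are reciprocal modulo $\p$. The two recurrences are then incompatible unless new characters keep contributing, and they must do so at bounded intervals in $n$. Galois conjugation turns each such character into a positive proportion.

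Several ingredients are borrowed. Expanding a product of four automorphic forms in two ways is a device from analytic number theory, found in Reznikov \cite{Re} and Michel--Venkatesh \cite{MV}. Nelson \cite{Ne} has studied the expansion of a product of two unary theta functions for such purposes. Hecke relations were used to pass from one non-zero value modulo $\p$ to infinitely many by Ono--Skinner \cite{OS} and Bruinier \cite{Br}, for quadratic twists. Conjugation by Frobenius goes back to Washington and Sinnott \cite{Si}. The new step here is the $p$-adic comparison of the two expansions of the triple product.

\section{Special values modulo $\p$}

Theorem \ref{main} is trivial if $L(\xi)=0$, so we assume in this section that $L(\xi)\neq0$.

\subsection{Definitions and normalizations}
Let $S$ consist of $\infty$, the primes dividing $N_fN_gD$, and the primes other than $\ell$ above which $\xi$ ramifies. Write $\N$ for the norm from $K$ to $\Q$, and $K^1$ for its kernel. For $v\neq\ell$, let $U_v=\cO_{K,v}^\times$ if $v$ splits in $K$, and $U_v=K_v^\times$ otherwise. Then $\X$ is the dual of
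\[
\cG=\A_K^\times\Big/K^\times\A^\times\prod_{v\neq\ell}U_v .
\]
If $\p$ is admissible, then $p\nmid\ell(\ell^2-1)h_K$, so the profinite group $\cG$ has order prime to $p$. The representation $\pi(\xi\chi)$ is cuspidal unless $\chi^2$ is the quotient of the Galois conjugate of $\xi$ by $\xi$. This excludes finitely many $\chi$.

Put $\cO_n=\Z_\ell+\ell^n\Z_\ell\sqrt{-D}$. The character $\xi\chi$ is trivial on $\Z_\ell^\times$. Let $c(\chi)$ be the least $c\geq 0$ such that it is trivial on $\cO_c^\times$. Then $\pi(\xi\chi)_\ell$ has conductor $\ell^{2c(\chi)}$. We write
\[
\eta=\Big(\frac{-D}{\ell}\Big),\qquad
\ba(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},\qquad
d=\begin{pmatrix}\ell^{-1}&0\\0&\ell\end{pmatrix}\in\SL_2(\Q_\ell),
\]
and we let $N$ and $\overline N$ be the upper and lower unipotent subgroups.

All our local representations are tempered. We realize them in their Whittaker models for the standard additive character $\psi$, and we identify an automorphic form with its Whittaker function. At finite places, maximal compact subgroups have volume $1$, and $W^0$ denotes the spherical vector with $W^0(1)=1$. On a local representation with central character $\omega$, we use the bilinear pairing
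\[
\langle W,W'\rangle=\int W(\ba(y))\,W'(\ba(-y))\,\omega^{-1}(y)\,d^\times y.
\]

Let $\Pi=\pi_1\otimes\pi_2\otimes\pi(\xi\chi)$, and let $\cP$ be the linear form on $\Pi$ given by integrating the product of three forms over $\PGL_2(\Q)\backslash\PGL_2(\A)$. For $\bw_v\in\Pi_v$, put
\[
I_v(\bw_v)=\int_{\PGL_2(\Q_v)}\langle\Pi_v(x)\bw_v,\bw_v\rangle\,dx.
\]
Suppose that $\pi(\xi\chi)$ is cuspidal, and that $\bw=\otimes\bw_v$ is the normalized spherical vector outside $S\cup\{\ell\}$. Ichino's formula \cite{Ic} states that
\begin{equation}\label{ichino}
\cP(\bw)^2=C_0\,L^{S\cup\{\ell\}}(\xi\chi)\prod_{v\in S\cup\{\ell\}}I_v(\bw_v),
\end{equation}
with $C_0\neq0$ independent of $\chi$. To put the formula in this shape, take as dual vector the twist of $\bw$ by the inverses of the central characters, which has the same period as $\bw$. Then express the Petersson pairings through Whittaker functions, which cancels the adjoint L-values.

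\subsection{Theta series}
Let $\Omega$ be the Weil representation of $\SL_2(\A)$ on $\cS(\A_K)$ attached to the norm form. It extends to the group of pairs $(x,h)\in\GL_2(\A)\times\A_K^\times$ with $\det x=\N h$, by the rule
\[
\Omega(\ba(\N h),h)\Phi(z)=|\N h|^{1/2}\Phi(zh).
\]
Put $\Theta_\Phi(x,h)=\sum_{z\in K}\Omega(x,h)\Phi(z)$, and consider the theta lift
\[
x\longmapsto\int_{K^1\backslash K^1(\A)}\Theta_\Phi(x,th)\,\xi\chi(th)\,dt\qquad(\N h=\det x).
\]
Extend it by left invariance under $\GL_2(\Q)$, and by zero elsewhere. The result lies in $\pi(\xi\chi)$; see \cite{JL,HK91}. For $\Phi=\otimes\Phi_v$, its Whittaker function is $\prod W_{\Phi_v}$, where
\begin{equation}\label{whit}
W_{\Phi_v}(\ba(y))=|y|^{1/2}\int_{\N h=y}\Phi_v(h)\,\xi\chi(h)\,dh.
\end{equation}
At an unramified place, the characteristic function of $\cO_{K,v}$ gives $W^0$.

\subsection{Explicit formulae for L-values}
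We need test vectors at $S$ that serve for all $\chi$ at once. Given $\bv_v\in\pi_{1,v}\otimes\pi_{2,v}\otimes\cS(K_v)$, let $\bw_v(\chi)\in\Pi_v$ be its image under $\Phi_v\mapsto W_{\Phi_v}$.

At infinity, take the vector of weight $-k$ in $\pi_{1,\infty}$. Tensor it with the Rankin--Cohen bracket, of weight $k$, of the weight $l$ vector of $\pi_{2,\infty}$ and the weight $m$ vector $\bar z^{m-1}e^{-2\pi z\bar z}$ of $\cS(\C)$. Call the result $\bv_\infty$.

\begin{Lemma}\label{test}
The vectors $\bv_v$ at the finite places of $S$ can be chosen so that, for all $v\in S$ and $\chi\in\X$,
\[
I_v(\bw_v(\chi))=C_v\cdot(\text{a root of unity})\cdot L_v(\xi\chi),
\]
with $C_v\neq0$ independent of $\chi$. Here $L_\infty=1$.
\end{Lemma}

\begin{proof}
Suppose that $v$ does not split. Then $\chi_v=1$, so we need only $I_v\neq0$. By Jacquet's conjecture, proved in \cite{HK04}, and the local dichotomy \cite{Pr}, our assumptions imply that $\cP\neq0$ for $\chi=1$. So $I_v$ is a non-zero multiple of the square of the unique invariant trilinear form $\cT_v$. The functions $W_{\Phi_v}$ span a subspace $\pi^+$ whose translates span $\pi(\xi)_v$. Hence $\cT_v$ is non-zero on $\pi_{1,v}\otimes\pi_{2,v}\otimes\pi^+$. This suffices if $v$ is finite.

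If $v=\infty$, then $\pi^+$ is the $\SL_2(\R)$-module of lowest weight $m$. The tensor product of the modules of lowest weights $a$ and $b$ is the sum of those of lowest weights $a+b+2j$, for $j\geq0$. Since $k\geq l+m$, the form $\cT_\infty$ can therefore only pair the module of highest weight $-k$ with the module generated by the bracket. So $\cT_\infty(\bw_\infty)\neq0$.

Now suppose that $v$ splits. Then $\pi(\xi\chi)_v$ is the principal series attached to the two components $\mu_1,\mu_2$ of $\xi\chi$ at $v$. The function $W_{\Phi_v}$ is the Whittaker function of the Godement section attached to a partial Fourier transform of $\Phi_v$. Let $Z(s,\bv_v)$ be the corresponding Rankin--Selberg integral for $\pi_{1,v}\times\pi_{2,v}\otimes\mu_1$. By \cite[Lemma 3.4.2]{MV} and the local functional equation (see also \cite[\S5]{Hs21}),
\[
I_v(\bw_v(\chi))=C'_v\,\gamma(\tfrac12,\pi_{1,v}\times\pi_{2,v}\otimes\mu_1,\psi_v)\,Z(\tfrac12,\bv_v)^2,
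\]
with $C_v'\neq 0$ independent of $\chi$. By \cite[\S14]{Ja}, we can choose $\bv_v$ so that $Z(s,\bv_v)=L(s,\pi_{1,v}\times\pi_{2,v}\otimes\mu_1)$ when $\chi=1$. Twisting by $\chi$ merely shifts $s$, so the same identity holds for every $\chi$. The right side is then $C'_v$ times $L_v(\xi\chi)$ times an $\varepsilon$-factor, and $\chi$ changes the $\varepsilon$-factor by a root of unity.
\end{proof}

Fix these vectors, and take spherical vectors outside $S\cup\{\ell\}$. Then $\cP$ gives an invariant trilinear form $\cT_\chi$ on $\Pi_\ell$. Let $W^\flat\in\pi(\xi\chi)_\ell$ be the vector such that $W^\flat(\ba(y))$ is the characteristic function of $\Z_\ell^\times$. If $c=c(\chi)\geq1$, it is the newvector. Define
\[
A(\chi)=\begin{cases}\cT_\chi(W_1^0,\,W_2^0,\,W^0)&\text{if }c=0,\\
\cT_\chi(W_1^0,\,d^{c}W_2^0,\,W^\flat)&\text{if }c\geq1.\end{cases}
\]

\begin{Proposition}\label{formula}
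There is a constant $C\neq0$ such that, whenever $\pi(\xi\chi)$ is cuspidal,
\[
\Lalg(\xi\chi)=C\,u(\chi)\,A(\chi)^2,
\]
where $u(\chi)$ is a root of unity times a product of powers of $\ell$, $\ell-1$ and $\ell+1$.
\end{Proposition}

\begin{proof}
By \eqref{ichino} and Lemma \ref{test}, it remains to evaluate $I_\ell$. For an unramified representation, $\langle W^0,W^0\rangle=(1+\ell^{-1})L_\ell(1,\Ad)$. If $c=0$, the unramified formula of \cite{Ic} therefore gives $I_\ell=\ell(\ell+1)(\ell-1)^{-2}L_\ell(\xi\chi)$.

If $c\geq1$, then $L_\ell(\xi\chi)=1$ and $\langle W^\flat,W^\flat\rangle=1$. For two unramified representations and a third of conductor $\ell^{2c}$, Hu's formula \cite{Hu} states that
\[
\frac{I_\ell}{\langle W_1^0,W_1^0\rangle\langle W_2^0,W_2^0\rangle}
=\frac{1}{(\ell+1)\ell^{2c-1}}\prod_{i=1,2}\frac{(1-\gamma_i\ell^{-1})(1-\gamma_i^{-1}\ell^{-1})}{1+\ell^{-1}}.
\]
Hence $I_\ell=\ell^{3-2c}(\ell+1)^{-1}(\ell-1)^{-2}$.
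\end{proof}

\subsection{Integrality}

\begin{Lemma}\label{ring}
There is a finitely generated subring $R\subset\C$ with the following property. If $\pi(\xi\chi)$ is cuspidal, then $A(\chi)\in R[\chi]$, and $A(\chi^\sigma)=A(\chi)^\sigma$ for every automorphism $\sigma$ of $\C$ fixing $R$.
\end{Lemma}

\begin{proof}
Choose an integer $M\geq3$, prime to $\ell$, such that our vectors away from $\ell$ have level $M$. It can be taken independent of $\chi$. Put $c=c(\chi)$. In classical terms, $A(\chi)$ is a fixed finite linear combination of Petersson products
\[
\big\langle\,[\,\ell^{cl}g'(\ell^{2c}z),\ \theta'_\chi\,],\ f'\,\big\rangle
\]
on $\Gamma(M)\cap\Gamma_0(\ell^{2c})$, divided by the volume. Here $[\,\cdot\,,\cdot\,]$ is the Rankin--Cohen bracket. The forms $f'$ and $g'$ belong to fixed finite sets of cusp forms on $\Gamma(M)$, and depend on $\chi$ at most through $c$.

The Fourier coefficients of $\theta'_\chi$ are given by \eqref{whit} away from $\ell$, and by $W^\flat$ at $\ell$. They are finite linear combinations of values of $\chi$, with coefficients in a fixed finitely generated ring $R$. Enlarge $R$ to contain the coefficients of the forms $g'$, the $M$-th roots of unity, and the inverse of $M\ell(\ell+1)$. The bracket then has coefficients in $R[\chi]$, and is equivariant in $\chi$.

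By the $q$-expansion principle \cite{Ka}, the same is true of its normalized trace down to $\Gamma(M)$. On the finite-dimensional space $S_k(\Gamma(M))$, the Petersson product with $f'$ is a fixed linear combination of finitely many Fourier coefficients. We adjoin to $R$ the finitely many constants that have appeared.
\end{proof}

\subsection{The expansion over characters}
For $n\geq0$, let $\bv^{(n)}\in\pi_1\otimes\pi_2\otimes\cS(\A_K)$ have the components fixed above away from $\ell$, and the component
\[
W_1^0\otimes d^nW_2^0\otimes\mathbf 1_{\cO_n}
\]
at $\ell$. Write it as a finite sum of tensors $\varphi_1\otimes d^n\varphi_2\otimes\Phi_n$. For $h\in\A_K^\times$, define
\[
J_n(h)=\sum\int_{\SL_2(\Q)\backslash\SL_2(\A)}(\varphi_1\cdot d^n\varphi_2)(x\ba(\N h))\ \Theta_{\Phi_n}(x\ba(\N h),h)\,dx .
\]
By the condition on central characters, $\xi J_n$ is invariant under $K^\times\A^\times$. It is also invariant under $U_v$ for $v=\infty$ and for $v\notin S\cup\{\ell\}$, and under a subgroup of finite index in each remaining $U_v$. Let $F_n$ be the average of $\ell^{3n/2}\xi J_n$ over these finitely many cosets. It is a locally constant function on $\cG$.

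Integrating against $\chi$, first over $K^1\backslash K^1(\A)$, produces the theta lift. With the measure in $\cP$ suitably scaled, we obtain
\begin{equation}\label{fourier}
F_n=\ell^{3n/2}\sum_{\chi\in\X}A_n(\chi)\,\chi^{-1},\qquad
A_n(\chi)=\cT_\chi\big(W_1^0,\,d^nW_2^0,\,W_{\mathbf 1_{\cO_n}}\big).
\end{equation}
The next lemma describes how each term depends on $n$. Put
\[
E(X)=\prod_\pm(1-\eta\gamma_1^{\pm1}\ell^{-1/2}X)(1-\gamma_2^{\pm1}\ell^{-1/2}X),\qquad \kappa=1-\eta\ell^{-1}.
\]

\begin{Lemma}\label{old}
Let $c=c(\chi)$. The series $E(X)\sum_{n\geq0}\ell^{3n/2}A_n(\chi)X^n$ is a polynomial. If $c=0$, it has degree at most $3$ and constant term $A(\chi)$. If $c\geq1$, it equals
\[
\kappa^{-1}\ell^{c/2}A(\chi)\,X^c(1+\eta\ell^{-1/2}X)(1+\ell^{-1/2}X).
\]
\end{Lemma}

\begin{proof}
The first two vectors in $A_n(\chi)$ are fixed by $\ba(\Z_\ell^\times)$, so we may replace the third by its average $W$ over this group. By \eqref{whit},
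\[
W(\ba(y))=|y|^{1/2}\int_{h\in\cO_n,\ |\N h|=|y|}\xi\chi(h)\,d^\times h.
\]
The order $\cO_n$ is the disjoint union of $\ell^n\cO_0$ and the sets $\ell^i\cO_{n-i}^\times$ for $0\leq i<n$. The group $\cO_{n-i}^\times$ has index $\kappa\ell^{n-i}$ in $\cO_0^\times$. Also, $d$ acts on $\pi(\xi\chi)_\ell$ as $\eta\,\xi_\ell(\ell)\ba(\ell^{-2})$. Put $e=\max(c,1)$, and let $\delta$ be $1$ if $c=0$ and $0$ otherwise. We find that
\[
\ell^nW=\kappa^{-1}\sum_{i=0}^{n-e}\eta^id^iW^\flat+\delta\,\eta^nd^nW^0 .
\]
Set $\tau(i,j)=\cT_\chi(d^{-i}W_1^0,\,d^{e+j}W_2^0,\,W^\flat)$ for $i,j\geq0$. The invariance of $\cT_\chi$ gives
\begin{equation}\label{An}
\ell^nA_n(\chi)=\kappa^{-1}\sum_{i+j=n-e}\eta^i\tau(i,j)+\delta\,\eta^n\,\cT_\chi(d^{-n}W_1^0,W_2^0,W^0).
\end{equation}

Let $\phi$ be any $N(\Z_\ell)$-invariant linear form on $\pi_{1,\ell}$, and put $\phi_r=\phi(\ba(\ell^r)W_1^0)$. Let $\alpha,\alpha'$ be the Satake parameters. The Hecke relation gives
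\[
\ell\phi_{r+1}+\alpha\alpha'\phi_{r-1}=\ell^{1/2}(\alpha+\alpha')\phi_r\qquad(r\geq0).
\]
Since $\phi(d^{-i}W_1^0)=(\alpha\alpha')^{-i}\phi_{2i}$, it follows that
\begin{equation}\label{hecke}
(1-\gamma_1Y/\ell)(1-\gamma_1^{-1}Y/\ell)\sum_{i\geq0}\phi(d^{-i}W_1^0)Y^i
\end{equation}
is a polynomial of degree at most $1$. It equals $\phi_0(1+Y/\ell)$ if $\phi_{-1}=0$. Conjugating by the Weyl element gives the same statement for the values of an $\overline N(\Z_\ell)$-invariant form on the vectors $d^jW_2^0$.

These statements apply to each variable of $\tau(i,j)$, because $W^\flat$ is fixed by $N(\Z_\ell)$ and by $\overline N(\ell^{2e}\Z_\ell)=d^e\overline N(\Z_\ell)d^{-e}$. They also apply to the last term of \eqref{An}. Putting $Y=\ell^{1/2}X$, we obtain the assertion for $c=0$.

Now let $c\geq1$. The average of $W^\flat$ over $N(\ell^{-1}\Z_\ell)$ is zero, since $W^\flat(\ba(y))$ is supported on units. This group fixes $\ba(\ell^{-1})W_1^0$ and $d^{c+j}W_2^0$. So $\phi_{-1}=0$ in the first variable. The Atkin--Lehner element preserves the line of $W^\flat$, so the average of $W^\flat$ over $\overline N(\ell^{2c-1}\Z_\ell)$ is also zero. This gives the same vanishing in the second variable. Hence
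\[
\sum_{i,j}\tau(i,j)Y_1^iY_2^j=A(\chi)\prod_{r=1,2}\frac{1+Y_r/\ell}{(1-\gamma_rY_r/\ell)(1-\gamma_r^{-1}Y_r/\ell)}.
\]
Take $Y_1=\eta\ell^{1/2}X$ and $Y_2=\ell^{1/2}X$, and use \eqref{An}.
\end{proof}

\subsection{The expansion over forms of half-integral weight}
Define polynomials $H_n(t)$, for all $n\in\Z$, by
\[
H_{-1}=0,\qquad H_0=1,\qquad H_{n+1}+H_{n-1}=tH_n .
\]
They satisfy $H_{-2-n}=-H_n$.

Let $\widetilde{\SL}_2(\Q_\ell)$ be the metaplectic double cover. It splits over $\SL_2(\Z_\ell)$, since $\ell$ is odd. Let $\Omega_a$ denote the Weil representation attached to the quadratic form $az^2$. Let $\Delta$ be a lift of $d$, multiplied by the root of unity for which $\Omega_D(\Delta)\Phi(z)=\ell^{1/2}\Phi(z/\ell)$. For $n\geq1$, define an operator on the spherical vectors of any genuine representation by
\[
T_n=(\ell+1)\ell^{2n-1}\int_{\SL_2(\Z_\ell)}x\,\Delta^n\,dx .
\]
This is the Hecke operator of the double coset of $d^n$. The following relations are classical. We include a proof to fix the normalization.

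\begin{Lemma}\label{meta}
For $n\geq1$, we have $\ell^{-n}T_n=H_n(T_1/\ell)-\ell^{-1}H_{n-2}(T_1/\ell)$.
\end{Lemma}

\begin{proof}
Put $T_0=1$. Multiplication of double cosets gives $T_1T_n=T_{n+1}+x_nT_n+y_nT_{n-1}$, with universal constants $x_n,y_n$. Apply this to the spherical vector $\mathbf 1_{\Z_\ell}$ of $\Omega_{Du}$, for $u\in\Z_\ell^\times$. There $T_n$ acts by $(\frac u\ell)^n(\ell+1)\ell^{3n/2-1}$ for $n\geq 1$. Using both values of the Legendre symbol, we get $x_n=0$, $y_1=\ell^2+\ell$, and $y_n=\ell^2$ for $n\geq2$. The lemma follows by induction.
\end{proof}

\begin{Proposition}\label{half}
Let $h\in\A_K^\times$ have trivial components at $\ell$ and $\infty$. There are $x_1,\dots,x_r\in\C$ and $t_1,\dots,t_r\in\overline\Z[1/\ell]$ such that the sequence $s_n=\sum_ix_iH_n(t_i)$ satisfies
\[
F_n(h)=s_n-\ell^{-1}s_{n-2}\qquad\text{for all }n\geq0.
\]
\end{Proposition}

\begin{proof}
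The average defining $F_n$ involves only places of $S$, so it is enough to treat $\ell^{3n/2}J_n(h)$. Translation by $h$ changes only the data at the finite places other than $\ell$, and we absorb it into these data.

The orthogonal decomposition $K=\Q\oplus\Q\sqrt{-D}$ gives $\Omega=\Omega_1\otimes\Omega_D$. Away from $\ell$, each Schwartz function that occurs is a finite sum of products of functions of one variable, and is independent of $n$. At infinity, the factors are polynomials times Gaussians. At $\ell$, we have
\[
\mathbf 1_{\cO_n}=\mathbf 1_{\Z_\ell}\otimes\ell^{-n/2}\,\Omega_D(\Delta^n)\mathbf 1_{\Z_\ell}.
\]
Thus $\ell^{n/2}\Theta_{\Phi_n}$ is a finite sum of products $\vartheta_1\cdot\Delta^n\vartheta_2$, where $\vartheta_1,\vartheta_2$ are unary theta functions independent of $n$. Put $\varphi'=\varphi_1\vartheta_1$ and $\varphi''=\varphi_2\vartheta_2$. Both are genuine, rapidly decreasing, and spherical at $\ell$. We conclude that $\ell^{n/2}J_n(h)$ is a finite sum of integrals
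\[
\int\varphi'\cdot\Delta^n\varphi''\,dx .
\]
For $n\geq1$, such an integral equals $(\ell+1)^{-1}\ell^{1-2n}\int\varphi'\cdot T_n\varphi''\,dx$.

The archimedean components of $\varphi_2$ and $\vartheta_2$ lie in lowest weight modules. So $\varphi''$ is a finite sum of Maass derivatives of Rankin--Cohen brackets, which are holomorphic cusp forms of half-integral weight and level prime to $\ell$. On such forms, $T_1$ is Shimura's operator $T(\ell^2)$, up to a power of $\ell^{1/2}$ and a commuting operator of finite order. It is therefore diagonalizable, with eigenvalues in $\overline\Z[1/\ell]$; see \cite{Sh,SS}. We may thus assume that $T_1\varphi''=\ell t\varphi''$, with $t\in\overline\Z[1/\ell]$. Lemma \ref{meta} now gives
\[
\ell^n\int\varphi'\cdot\Delta^n\varphi''\,dx=\frac{H_n(t)-\ell^{-1}H_{n-2}(t)}{1+\ell^{-1}}\int\varphi'\varphi''\,dx
\]
for $n\geq1$. This also holds for $n=0$, because $H_{-2}=-1$.
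\end{proof}

\subsection{Comparison of the two expansions}
Let $X$ act on sequences indexed by $\Z$ through $(Xs)_n=s_{n-1}$.

\begin{Lemma}\label{rec}
Let $s_n=\sum_{i=1}^rx_iH_n(t_i)$, with $x_i\in\overline\Q_p$ and $t_i\in\overline\Z_p$. Let $Q\in\overline\Z_p[X]$ be such that $Q(X)$ and $Q(X^{-1})$ generate the unit ideal of $\overline\Z_p[X^{\pm1}]$. Put $b=Q(X)s$. Then every set of $2r$ consecutive integers contains an $n$ with
\[
|b_n|_p\geq\sup_{j\in\Z}|s_j|_p .
\]
\end{Lemma}

\begin{proof}
The sequence $b$ is killed by $\prod_i(1-t_iX+X^2)$. This polynomial is integral, and its first and last coefficients are $1$. So every term of $b$ is an integral combination of any $2r$ consecutive terms, and $\sup|b_n|_p$ is attained among those terms.

The symmetry $s_{-2-n}=-s_n$ gives $(Q(X^{-1})s)_n=-b_{-2-n}$. By the hypothesis on $Q$, each $s_j$ is therefore an integral combination of terms of $b$.
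\end{proof}

\begin{Proposition}\label{gaps}
Suppose that $\p$ is admissible. There is an integer $r$ such that, for every $n_0\geq4$, some $\chi\in\X$ satisfies
\[
n_0-2\leq c(\chi)<n_0+2r\qquad\text{and}\qquad|A(\chi)|_p\geq|A(1)|_p .
\]
\end{Proposition}

\begin{proof}
Let $c=c(1)$. By \eqref{fourier} and Lemma \ref{old}, the mean value of $F_c$ on $\cG$ is a $p$-adic unit times $A(1)$. Since $\cG$ has order prime to $p$, there is an $h$ with $|F_c(h)|_p\geq|A(1)|_p$. By weak approximation, we may represent $h$ by an idele that is trivial at $\ell$ and $\infty$. Let $s$ be the sequence given by Proposition \ref{half}. Then $\sup|s_j|_p\geq|A(1)|_p$.

Put
\[
Q(X)=E(X)(1-\ell^{-1}X^2)=\prod_x(1-x\ell^{-1/2}X),
\]
where $x$ runs over the six units $\pm1,\ \eta\gamma_1^{\pm1},\ \gamma_2^{\pm1}$. A common root of $Q(X)$ and $Q(X^{-1})$ modulo $\p$ would give $\ell\equiv xy$ for two such units. This is excluded by \eqref{adm}. So Lemma \ref{rec} applies, and gives an $n$ with $n_0\leq n<n_0+2r$ and $|b_n|_p\geq|A(1)|_p$.

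Since $n\geq4$, the number $b_n$ is the coefficient of $X^n$ in $E(X)\sum_{j\geq0}F_j(h)X^j$. By \eqref{fourier} and Lemma \ref{old}, it is an integral linear combination of the $A(\chi)$ with $n-2\leq c(\chi)\leq n$. One of these must have absolute value at least $|A(1)|_p$.
\end{proof}

We can now prove the first two theorems of the introduction.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathfrak Y$ be the set of $\chi\in\X$ such that $\pi(\xi\chi)$ is cuspidal and $|A(\chi)|_p\geq|A(1)|_p$. By Proposition \ref{formula}, every $\chi\in\mathfrak Y$ satisfies the inequality of the theorem. When $c(\chi)$ is large, $\chi$ has conductor $\ell^{c(\chi)}$. So, by Proposition \ref{gaps}, the integers $n$ for which $\mathfrak Y$ contains a character of conductor $\ell^n$ form an infinite set with bounded gaps.

The ring $R$ of Lemma \ref{ring} is finitely generated, so it lies in a finite extension $F$ of $\Q_p$. The group $\operatorname{Gal}(\overline\Q_p/F)$ preserves absolute values. By the same lemma, it therefore permutes the characters in $\mathfrak Y$ of any given large conductor.

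The ring class group of conductor $\ell^n$ is an extension of that of conductor $\ell$ by a cyclic group of order $\ell^{n-1}$. So a character of conductor $\ell^n$ has order divisible by $\ell^{n-1}$. As $p\neq\ell$, it has at least $\epsilon\ell^n$ conjugates over $F$, with $\epsilon>0$ independent of $n$. There are only $O(\ell^n)$ characters of conductor at most $\ell^n$. Hence $\mathfrak Y$ has positive proportion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{units}]
The assertions concern algebraic numbers, so we may choose any identification of $\C$ with $\overline\Q_p$ that induces $\p$. Enlarge $R$ to contain the constant $C$ of Proposition \ref{formula}. By Noether normalization, there are algebraically independent $y_1,\dots,y_j\in\C$ and an integer $M'$ such that $R$ is integral over $\overline\Z[1/M'][y_1,\dots,y_j]$. For $p\nmid M'$, choose the identification so that the $y_i$ go to algebraically independent elements of $\Z_p$. Then $R\subset\overline\Z_p$.

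The first statement now follows from Proposition \ref{formula} and Lemma \ref{ring}, provided that $p\nmid\ell(\ell^2-1)$. For large $p$, the prime $\p$ is admissible and $\Lalg(\xi)$ is a unit. The second statement then follows from the first and Theorem \ref{main}.
\end{proof}

\section{Iwasawa invariants}\label{s3}

We keep the notation of the introduction, and fix an isomorphism $\cO[\chi][[\Gamma]]\cong\cO[\chi][[T]]$. For a non-zero power series $\Lp$, the invariant $\mu(\Lp)$ is the least valuation of a coefficient, and $\lambda(\Lp)$ is the first index at which this valuation is attained. Let $\varpi$ be a uniformizer of $\cO$. If $\p$ is admissible, every $\chi\in\X$ has order prime to $p$, so $\varpi$ is also a uniformizer of $\cO[\chi]$.

\begin{proof}[Proof of Theorem \ref{iwasawa}]
Let $\nu$ be a character of $\Gamma$ of large finite order, and put $\epsilon=\ord\nu(T)>0$. We may assume that $\epsilon\lambda(\Lp_1)<\ord\varpi$, and that $\pi(\xi\nu)$ is cuspidal. Then
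\[
\ord\nu(\Lp_1)=\mu(\Lp_1)+\epsilon\lambda(\Lp_1).
\]

The character $\xi\nu$ satisfies our running assumptions. Indeed, $\nu$ is trivial on $\A^\times$. It is also trivial at each non-split place other than $p$, since it is unramified there and has odd order. At the split places and at $p$, one of the three local representations is a principal series. So all local signs remain $+1$.

Admissibility does not depend on $\xi$, so we may apply Theorem \ref{main} to $\xi\nu$. By \eqref{interp}, we get $\ord\nu(\Lp_\chi)\leq\ord\nu(\Lp_1)$ for a positive proportion of $\chi$. For these $\chi$, we have $\Lp_\chi\neq0$ and
\[
\mu(\Lp_\chi)+\min\big(\epsilon\lambda(\Lp_\chi),\,\ord\varpi\big)\leq\mu(\Lp_1)+\epsilon\lambda(\Lp_1)<\mu(\Lp_1)+\ord\varpi .
\]
Both $\mu$-invariants are integer multiples of $\ord\varpi$, so $\mu(\Lp_\chi)\leq\mu(\Lp_1)$. If they are equal, the same inequality gives $\lambda(\Lp_\chi)\leq\lambda(\Lp_1)$.
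\end{proof}

It remains to recall Hsieh's construction \cite[Theorem A]{Hs21}. Assume the following.
\begin{enumerate}
\item We have $l,m\geq2$, and the greatest common divisor of the three levels is squarefree.
\item The prime $p$ is odd, splits in $K$, and divides neither $\ell h_K$ nor the levels.
\item The forms $f$ and $g$ are ordinary at $\p$, and the residual representation of $f$ is absolutely irreducible and $p$-distinguished.
\end{enumerate}
Hsieh attaches an integral $p$-adic L-function to the Hida families through $f$, $g$ and $\theta(\xi\chi)$. Specializing the first two families to $f$ and $g$ gives $\Lp_\chi\in\cO[\chi][[\Gamma]]$. His interpolation formula implies that, for $\nu$ of finite order,
\begin{equation}\label{hsieh}
\nu(\Lp_\chi)^2=\text{unit}\cdot C'\cdot\Big(\frac{\mathfrak c_f}{\mathcal E(f)}\Big)^2\cdot\mathcal E_p(\chi\nu)\cdot\Lalg(\xi\chi\nu).
\end{equation}
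Here $C'$ is a non-zero algebraic number independent of $\p$, $\chi$ and $\nu$, and $\mathfrak c_f$ is the congruence number of $f$. We have $\mathcal E(f)=(1-\beta_p/\alpha_p)(1-\beta_p/p\alpha_p)$, where $\alpha_p$ is the unit root of the Hecke polynomial of $f$ at $p$, and $\beta_p$ is the other root.

If $\nu\neq1$, the modified Euler factor $\mathcal E_p(\chi\nu)$ is the inverse of an $\varepsilon$-factor, whose valuation does not depend on $\chi$. Thus \eqref{interp} holds. If $\nu=1$, it is the square of a product of four terms $1-x\chi(\mathfrak q)^{\pm1}$. Here $\mathfrak q$ is a prime of $K$ above $p$, and each $x$ is $\p$-integral and independent of $\chi$.

\begin{proof}[Proof of Corollary \ref{cor}]
For large $p$, conditions (1)--(3) hold, and $C'$ and $\mathfrak c_f$ are units. The factor $\mathcal E(f)$ is a unit because $k\geq4$. The class of $\mathfrak q$ generates an open subgroup of $\cG$, so each root of unity occurs as $\chi(\mathfrak q)$ for only finitely many $\chi$. These roots of unity have order prime to $p$, and so remain distinct modulo $\p$. Hence $\mathcal E_p(\chi)$ is a unit for all but finitely many $\chi$.

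By Theorem \ref{units}, and \eqref{hsieh} with $\nu=1$, the constant term of $\Lp_\chi$ is a unit for a positive proportion of $\chi$. For these characters, $\mu(\Lp_\chi)=\lambda(\Lp_\chi)=0$.
\end{proof}

\end{document}
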